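# The twist conjecture for Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any two Artin generating sets of a group with the same reflections are twist equivalent. This is the strong twist conjecture of Jones, Mangioni and Sartori, and it implies the conjecture of Brady, McCammond, Mühlherr and Neumann. We also prove the ribbon conjecture for all Artin groups.

## 1. Introduction

Let $S$ be a finite Artin generating set of a group $A$, with labels $m_{st}\in\{2,3,\dots,\infty\}$. Its set of *reflections* $R_S$ consists of all conjugates of elements of $S$.

Two generators are *adjacent* if $m_{st}<\infty$. Cliques and connectedness refer to this *defining graph*. The *Coxeter diagram* instead joins $s$ and $t$ when $m_{st}\ge3$, and irreducibility refers to that diagram. For $J\subseteq S$, put $J^\perp=\{s\notin J: m_{sj}=2\text{ for all }j\in J\}$. If $J$ is *spherical*, meaning that its Coxeter group is finite, $\Delta_J$ denotes its Garside element.

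Suppose $S=J\sqcup J^\perp\sqcup B\sqcup C$, where $J$ is irreducible and spherical, and no element of $B$ is adjacent to an element of $C$. The *twist of $B$ about $J$* replaces $B$ by $\Delta_J^{\pm1}B\Delta_J^{\mp1}$. The result is an Artin generating set [BMMN, Theorem 4.5]. We allow $B$ or $C$ to be empty, so conjugations are compositions of twists. The resulting relation is the *twist equivalence* of [JMS].

**Theorem A.** *Any two Artin generating sets $S,U$ of a group with $R_S=R_U$ are twist equivalent.*

For $N\subseteq S$, an *$N$-ribbon* is a product $\delta_k\cdots\delta_1$ with $\delta_i=\Delta_{J_i}^{\pm1}$, where $J_i$ is irreducible and spherical, and
$$N_0=N,\qquad N_{i-1}\subseteq J_i\cup J_i^\perp,\qquad N_i=\delta_iN_{i-1}\delta_i^{-1}\subseteq S .$$

**Theorem B.** *In any Artin group, if $N\subseteq S$ and $gNg^{-1}\subseteq S$, then $g$ is an $N$-ribbon.*

With Lemma 2.1(a) and fact (F3) below, this gives the ribbon conjecture in its usual form. The case $|N|=1$ is the vertex ribbon property of [JMS].

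**Corollary C.** *Conjecture 8.2 of [BMMN] holds. It is decidable whether two labelled graphs admit a reflection-preserving isomorphism between their Artin groups. The group of automorphisms of $A$ preserving $R_S$ is finitely generated.*

*Proof.* The first statement is Theorem A at the level of defining graphs. The twist class of a labelled graph is finite and computable, which gives the second. For the third, the automorphism group acts on the connected, locally finite graph of generating sets and twists, with finite stabilisers and finitely many orbits. ∎

### Previous results

Jones, Mangioni and Sartori [JMS] proved Theorem A for connected defining graphs under two hypotheses: that it holds for every maximal connected subgraph without separating vertices, and that all cliques have the vertex ribbon property. Building on work of many authors, they verified these hypotheses when the pieces are right-angled, lie in certain large-type classes, or have type $A_n$, $B_n$ or $D_n$ with $n\neq5$ in the last case. Paris and Soroko [PS] added $D_5$. Twist equivalence of the defining graphs was known in large type [V, MV]. Theorem A removes all hypotheses.

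The ribbon conjecture was known in spherical, FC and two-dimensional type [P, G1, G2, G3].

Fioravanti [F] recently proved the twist conjecture for Coxeter groups. That theorem does not compare Artin generating sets with the same image in the Coxeter group, and we do not use it.

### Method and credit

Sections 3–7 use the categorical action of Heng and Licata [HL]. The use of an extra vertex, of harmonic replacements of layer multiplicities, and of convex hulls of subobjects to isolate a layer is due to OpenAI's proofs of the $K(\pi,1)$ and parabolic intersection conjectures [O1, O2]. Proposition 4.3 is a version of that mechanism which applies to a general class of objects and moves only by ribbons. Its first step follows the finite-type argument of Hara and Wemyss [HW].

Proposition 5.1 is a variant of the detection theorem of [O2] and is not claimed as new. We prove it in the form we need, so no result of [O1, O2] is assumed.

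Section 8 reduces Theorem A to complete graphs. It uses the visual decompositions of Mihalik and Tschantz [MT], as does [F], together with a new induction involving auxiliary right-angled generators.

## 2. Parabolic subgroups

Write $A_X=\langle X\rangle$, and let $g\mapsto\bar g$ be the map to the Coxeter group $W$. For $w\in W$, let $\sigma_w$ be the positive lift of a reduced word. Let $w_J$ be the longest element of a finite $W_J$. The simple roots satisfy $(\alpha_s,\alpha_s)=2$ and $(\alpha_s,\alpha_t)=-2\cos(\pi/m_{st})$. We use four known facts.

* **(F1)** [vdL] $X$ is an Artin generating set of $A_X$, and $A_X\cap A_Y=A_{X\cap Y}$. So each $g$ has a *support*, the least $X$ with $g\in A_X$.
* **(F2)** [BS] If $T$ is spherical, the order $g\preceq\beta g$ ($\beta$ positive) makes $A_T$ a lattice with finite intervals. If $T$ is also irreducible, the elements of $A_T$ conjugating $T$ to itself are the powers of $\Delta_T$.
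* **(F3)** [D, Proposition 5.5] Suppose $w\alpha_j$ is simple for all $j\in N$. Then $w$ is a length-additive product of elements $w_Jw_{J\setminus i}$, where $i$ lies outside the current image $N'$ of $N$, and $J$ is the irreducible component of $N'\cup\{i\}$ containing $i$. In particular $\sigma_w$ is an $N$-ribbon.
* **(F4)** [BP, §2] For $X\subseteq S$ there is a map of sets $\pi_X\colon A\to A_X$ with $\pi_X(1)=1$ and $\pi_X(ag)=a\pi_X(g)$ for $a\in A_X$. It is computed as follows. Let $p=\pi_X(g)$ and $s\in S$. If $\overline{gsg^{-1}}\notin W_X$, then $\pi_X(gs^{\pm1})=p$. Otherwise $\overline{gsg^{-1}}=\overline{pxp^{-1}}$ for some $x\in X$, and $\pi_X(gs^{\pm1})=px^{\pm1}$. In particular $\pi_X(A_D)\subseteq A_D$ for every $D\subseteq S$.

**Lemma 2.1.** *Let $p=\pi_X(g)$.*

(a) *$gSg^{-1}\cap A_X\subseteq pXp^{-1}$. Hence if $gA_Yg^{-1}\le A_X$, then $|Y|\le|X|$, and the two groups are equal exactly when $|Y|=|X|$.*

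(b) *$A_X\cap gA_Yg^{-1}\subseteq pA_{X_0}p^{-1}$, where $X_0=\{x\in X:\overline{pxp^{-1}}\in\bar gW_Y\bar g^{-1}\}$.*

(c) *If $a\in A_X$, $s\in S\setminus X$ and $asa^{-1}\in S$, then $a\in A_{s^\perp}$.*

*Proof.* (a) If $r=gsg^{-1}\in A_X$, then $rp=\pi_X(gs)=px$ for some $x\in X$.

(b) Induction on word length gives $\pi_X(gb)\in pA_{X_0}$ for $b\in A_Y$. If $a=gbg^{-1}\in A_X$, then $ap=\pi_X(gb)$.

(c) By (F1), $asa^{-1}=s$, so $a\in A_X\cap sA_Xs^{-1}$. Apply (b) with $g=s$ and $Y=X$. Here $p=1$ and $X_0=X\cap s^\perp$. ∎

## 3. The categorical action

Let $I=S$, or let $I=S\sqcup\{o\}$ with labels $m_{os}\in\{2,3\}$. We recall the 2-Calabi–Yau category of [HL], with the edge objects chosen as in [O1, O2].

Let $\mathcal F$ be the product of one Temperley–Lieb–Jones fusion category over $\mathbb C$, of loop value $2\cos(\pi/m_{ij})$, for each pair with $4\le m_{ij}<\infty$. Let $V_{ij}$ be the generating object of that factor. For $m_{ij}=2,3,\infty$ put $V_{ij}=0,\ \mathbf 1,\ \mathbf 1\oplus\mathbf 1$ respectively. The dimension function $d$ of $\mathcal F$ satisfies $d(V_{ij})=2\cos(\pi/m_{ij})$. A simple object $a$ has $d(a)\ge1$, with equality exactly when $a$ is invertible.

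Form the graded category with objects $aP_i$, for $a\in\mathcal F$ and $i\in I$, and morphisms
$$\operatorname{Hom}^0(aP_i,bP_i)=\operatorname{Hom}^2(aP_i,bP_i)=\mathcal F(a,b),\qquad \operatorname{Hom}^1(aP_i,bP_j)=\mathcal F(a,b\otimes V_{ij})\quad(i\ne j).$$
Two maps of degree one compose to zero unless their indices are $i\to j\to i$. In that case they compose by evaluation, with a sign $\varepsilon_{ij}=-\varepsilon_{ji}$. Let $\mathcal C=\mathcal C(I)$ be the triangulated category of twisted complexes. It contains $\mathcal C(S)$ as a full subcategory, and $\mathcal F$ acts on it on the left.

The trace of $\mathcal F$ gives a nondegenerate graded-symmetric pairing of degree 2. Hence $\operatorname{Hom}(X,Y)\cong\operatorname{Hom}(Y,X[2])^*$. From now on $a$ runs over the simple objects of $\mathcal F$. Put
$$h^k(X,Y)=\sum_a d(a)\dim\operatorname{Hom}(aX,Y[k]),\qquad h^*=\sum_k h^k .$$
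Then $h^k(X,Y)=h^{2-k}(Y,X)$ and $h^k(aX,Y)=h^k(X,aY)=d(a)h^k(X,Y)$. Write $X\perp Y$ if $h^*(X,Y)=0$. Write $X\approx Y$ if $X\cong aY[k]$ for some $k$ and some invertible $a$.

A *simple-minded collection* is a set of objects generating a triangulated category, with no morphisms of negative degree, and with only scalar endomorphisms in degree zero. It is standard that these are the simple objects in the finite-length heart of a bounded t-structure.

The objects $aP_i$ form such a collection. Let $\mathcal H$ be its heart, and call the cohomology objects $H^kX$ the *layers* of $X$. Let $\mathcal C^{[b,n]}$ consist of the objects whose layers lie in degrees $b,\dots,n$. Let $\mathcal H_T$ consist of the objects of $\mathcal H$ whose composition factors $aP_i$ all have $i\in T$. Define classes in $\mathbb R^I$ by $[aP_i]=d(a)\alpha_i$. The Euler form $\sum(-1)^kh^k$ is $([X],[Y])$, so for $M,L\in\mathcal H$,
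$$([M],[L])=h^0(M,L)+h^0(L,M)-h^1(M,L).\tag{1}$$

Suppose the objects $aE$ are spherical and have no morphisms of any degree to one another, as for $E=P_i$. The product $\mathrm{tw}_E$ of their spherical twists [ST] is an autoequivalence commuting with $\mathcal F$, with triangles
$$\bigoplus_{a,k}\operatorname{Hom}(aE,X[k])\otimes aE[-k]\longrightarrow X\longrightarrow \mathrm{tw}_EX.\tag{2}$$
It satisfies $\mathrm{tw}_EE=E[-1]$, and it depends on $E$ only up to $\approx$.

Letting $i$ act by $\mathrm{tw}_{P_i}$ defines an action of the Artin group on $I$ on isomorphism classes of objects. Indeed, for $3\le m=m_{ij}<\infty$, the objects $aP_i,aP_j$ form disjoint $A_{m-1}$-chains. In the braid group on $m$ strands, the products of the odd and of the even generators satisfy the Artin relation of length $m$ [BS].

We have $[gX]=\bar g[X]$ and $g\,\mathrm{tw}_E\,g^{-1}=\mathrm{tw}_{gE}$. By (2), *elements of $A_T$ do not change the coordinates of $[H^kX]$ outside $T$.*

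**Lemma 3.1.** *Let $T\subseteq S$, $w\in W_T$, $X\in\mathcal C^{[b,n]}$ and $M=H^nX$.*

(a) *$\sigma_w\mathcal H\subseteq\mathcal C^{[0,1]}$ and $\sigma_w^{-1}\mathcal H\subseteq\mathcal C^{[-1,0]}$. Each $\sigma_w^{\pm1}P_i$ has a single nonzero layer.*

(b) *$(\mathcal H\cap\sigma_w\mathcal H[1],\ \mathcal H\cap\sigma_w\mathcal H)$ is a torsion pair in $\mathcal H$. The torsion part $B_w$ of $M$ lies in $\mathcal H_T$, and $[H^n(\sigma_w^{-1}X)]=w^{-1}[M/B_w]$.*

(c) *If $M$ has no nonzero quotient in $\mathcal H_T$, then $\sigma_wX\in\mathcal C^{[b,n]}$. If $H^bX$ has no nonzero subobject in $\mathcal H_T$, then $\sigma_w^{-1}X\in\mathcal C^{[b,n]}$.*

(d) *For $s\in S$, we have $sX\in\mathcal C^{\le n}$ if and only if $h^0(M,P_s)=0$.*

*Proof.* A heart $\mathcal H'\subseteq\mathcal C^{[0,1]}$ is a tilt of $\mathcal H$ [HRS]. That is, $\mathcal H$ has the torsion pair $(\mathcal H\cap\mathcal H'[1],\mathcal H\cap\mathcal H')$, and $\mathcal H'$ has the torsion pair $(\mathcal H'\cap\mathcal H,\mathcal H'\cap\mathcal H[-1])$. Simple objects are torsion or torsion-free.

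Suppose $\sigma_w\mathcal H\subseteq\mathcal C^{[0,1]}$ and $w\alpha_s>0$. Then $\sigma_wP_s\in\mathcal H$. Now $sP_s=P_s[-1]$, and $sP_j\in\mathcal H$ for $j\ne s$. So $\sigma_ws\mathcal H\subseteq\mathcal C^{[0,1]}$, and (a) follows by induction on length.

An object of $\mathcal H$ which $\sigma_w^{\pm1}$ moves entirely to another degree lies in $\mathcal H_T$. So the two torsion pairs give (b) and (c). For (d), use (c) and $h^{-n-1}(sX,P_s)=h^{-n}(X,P_s)=h^0(M,P_s)$. ∎

Call $X$ *tight* if $\hat X=\bigoplus_aaX$ has no endomorphisms of negative degree and $\operatorname{End}(\hat X)$ is semisimple. The action of $A$ preserves tightness.

**Lemma 3.2.** *Let $X\in\mathcal C^{\le n}$ be tight, $M=H^nX$ and $l<n$.*

(a) *$h^1(M,H^lX)=0$.*

(b) *If $\tau_{<l}X\perp P_i$ and $h^0(P_i,H^lX)\ne0$, then $h^l(P_i,X)\neq0$ and $h^0(M,P_i)=0$.*

*Proof.* (a) Consider the spectral sequence
$$E_2^{p,q}=\bigoplus_k\operatorname{Hom}(H^k\hat X,H^{k+q}\hat X[p])\Rightarrow\operatorname{Hom}(\hat X,\hat X[p+q]).$$
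It is concentrated in $0\le p\le2$, so the column $p=1$ survives. Hence $E_2^{1,q}=0$ for $q<-1$. The term $E_2^{1,-1}$ is a quotient of the ideal of endomorphisms that vanish on cohomology. That ideal is nilpotent, hence zero.

(b) An inclusion $aP_i\to H^lX$ lifts to a map $aP_i[-l]\to X$. If $h^0(M,P_i)\ne0$, then some $a'M$ surjects onto $aP_i$. The composite $a'X\to aP_i[-n]\to X[l-n]$ is nonzero on $H^n$, contradicting tightness. ∎

## 4. Moving tight objects into the heart

Vectors are compared coordinatewise, and $|y|=\sum y_i$. By Perron–Frobenius, an irreducible non-spherical set is the support of a vector $v\geq0$ with $(v,\alpha_i)\le0$ for all $i\in I$.

Let $x\ge0$ in $\mathbb R^I$. The vectors $0\le y\le x$ with $(y,\alpha_i)\le0$ for all $i\in S$ form a compact set, closed under coordinatewise maximum. Let $y(x)$ be its largest element; it is monotone in $x$. Put $T(x)=\{i:y(x)_i<x_i\}$.

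**Lemma 4.1.** *Let $y=y(x)$ and $T=T(x)$.*

(a) *$T$ is a spherical subset of $S$, and $(y,\alpha_i)=0$ for $i\in T$.*

(b) *Let $T\subseteq T'\subseteq S$, with $T'$ spherical and $(y,\alpha_i)=0$ for $i\in T'$. If $x'\ge0$ agrees with $x$ outside $T'$, then $y(x')\le y$, with equality exactly when $x'\ge y$.*

(c) *As $M$ ranges over $\mathcal H$, the number $|y([M])|$ takes finitely many values below any bound.*

*Proof.* (a) Otherwise we could enlarge $y$ by a small multiple of some $\alpha_i$ or of a Perron–Frobenius vector.

(b) The positive part $v$ of $y(x')-y$ is supported in $T'$. It satisfies $(v,v)\le(v,y(x')-y)\le0$, so $v=0$. The equality statement follows from the definition.

(c) The vector $y$ is determined by $T$ and by its coordinates outside $T$. These lie in $\sum_a\mathbb N\,d(a)$. ∎

Now let $T\subseteq S$ be spherical and $M\in\mathcal H$. Let $y$ agree with $[M]$ outside $T$ and satisfy $(y,\alpha_i)=0$ for $i\in T$. Define a polytope and its support function by
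$$\Pi=\operatorname{conv}\{[M/B]-y: B\subseteq M,\ B\in\mathcal H_T\}\subseteq\mathbb R^T,\qquad f(\lambda)=\max_\Pi\lambda\quad(\lambda\in(\mathbb R^T)^*).$$
For $w\in W_T$, let $K_w$ be the chamber $\{\lambda:\lambda(w\alpha_i)\ge0\text{ for all }i\in T\}$.

**Lemma 4.2.** (a) *Put $x^w=w^{-1}[M/B_w]$. For $\lambda\in K_w$,*
$$f(\lambda)=\sum_{i\in T}\lambda(w\alpha_i)\,(x^w_i-y_i).$$

(b) *Let $s\in T$ with $h^0(M,P_s)=0$. Then $f(\lambda\circ\bar s)\le f(\lambda)$ whenever $\lambda(\alpha_s)\le0$. If also $h^1(M,P_s)=0$, then $f$ is $\bar s$-invariant.*

*Proof.* (a) By Lemma 3.1(b), $\lambda\le0$ on quotients of $B_w$, and $\lambda\ge0$ on subobjects of $M/B_w$ lying in $\mathcal H_T$. Hence $\lambda[B]\ge\lambda[B\cap B_w]\ge\lambda[B_w]$, and the maximum is attained at $B_w$. Finally, $wy=y$.

(b) Let $Q=M/B$, $p=h^0(P_s,Q)$ and $q=h^1(Q,P_s)$. By (1), $\bar s[Q]=[Q]-p\alpha_s+q\alpha_s$. Dividing $Q$ by its largest subobject in $\mathcal H_{\{s\}}$ shows that $[Q]-p\alpha_s-y\in\Pi$. This proves the first claim.

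If $h^1(M,P_s)=0$, then $q=h^0(B,P_s)$. Replacing $B$ by the kernel of its largest quotient in $\mathcal H_{\{s\}}$ shows that $[Q]+q\alpha_s-y\in\Pi$. The point $\bar s[Q]-y$ lies between these two points of $\Pi$. ∎

When $n$ is fixed and $X\in\mathcal C^{\le n}$, we write $y(X)$ and $T(X)$ for the data attached to $[H^nX]$.

**Proposition 4.3.** *Let $X\in\mathcal C^{[b,n]}$ be tight, with $b<n$, and suppose the index $o$ occurs in at most one layer. Let $N\subseteq S$ satisfy $X\perp P_j$ for all $j\in N$. Then there is an $N$-ribbon $r\in A_{T(X)}$ such that $rX\in\mathcal C^{[b,n]}$ and one of the following holds:*

* *$|y(rX)|<|y(X)|$;*
* *$H^n(rX)$ is orthogonal to all other layers of $rX$.*

*Proof.* Write $M=H^nX$, $x=[M]$, $y=y(X)$ and $T=T(X)$. For $j\in N$, the relation $X\perp P_j$ gives
$$h^0(M,P_j)=h^1(M,P_j)=0.\tag{3}$$
So $(x,\alpha_j)\ge0$ by (1), and hence $(x-y,\alpha_j)\ge0$. If $j\notin T$, this forces $j\in T^\perp$. Thus $N\subseteq T\cup T^\perp$.

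Call an $N$-ribbon $r\in A_T$ *admissible* if $rX\in\mathcal C^{[b,n]}$. Assume that the first alternative never occurs. By Lemma 4.1(b), every admissible $r$ has $y(rX)=y$ and $T(rX)\subseteq T$. Replacing $(X,N)$ by $(rX,rNr^{-1})$ with $T(rX)$ minimal, we may assume that
$$y(rX)=y\quad\text{and}\quad T(rX)=T\quad\text{for every admissible }r.\tag{4}$$

Let $l\le n$ be the largest integer such that all layers of degree less than $l$ are orthogonal to $\mathcal H_T$. After another replacement, we may assume that no admissible ribbon increases $l$.

*Step 1. If $l<n$, we may assume that $H^lX$ has no nonzero subobject in $\mathcal H_T$.*

Choose $w\in W_T$ of maximal length such that $w\alpha_j$ is simple for all $j\in N$ and $X'=\sigma_wX$ lies in $\mathcal C^{[b,n]}$. By (F3), $\sigma_w$ is admissible. Put $N'=\sigma_wN\sigma_w^{-1}$. The element $\sigma_w$ fixes $\tau_{<l}X$ and preserves $\mathcal C^{\ge l}$, so $\tau_{<l}X'\cong\tau_{<l}X$.

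Suppose $h^0(P_i,H^lX')\ne0$ for some $i\in T$. By Lemma 3.2(b), $h^l(\sigma_w^{-1}P_i,X)=h^l(P_i,X')\ne0$. In particular $i\notin N'$. Also $h^{l-1}(Q,X)=0$ for every $Q\in\mathcal H_T$, so $\sigma_w^{-1}P_i\notin\mathcal H_T[1]$. Therefore $w^{-1}\alpha_i>0$.

Let $J\subseteq T$ be the irreducible component of $N'\cup\{i\}$ containing $i$, and put $v=w_Jw_{J\setminus i}$. Since $w^{-1}\alpha_j>0$ for all $j\in J$, we have $\ell(vw)=\ell(v)+\ell(w)$. By Lemma 3.2(b) and (3), applied to $X'$, the layer $H^nX'$ has no nonzero quotient in $\mathcal H_J$. So $\sigma_{vw}X=\sigma_vX'\in\mathcal C^{[b,n]}$, contradicting the choice of $w$.

Replace $(X,N)$ by $(X',N')$. This does not change $l$.

*Step 2. The origin is an interior point of $\Pi$.*

Now $H^bX$ has no nonzero subobject in $\mathcal H_T$. Hence $\sigma_w^{-1}X\in\mathcal C^{[b,n]}$ for all $w\in W_T$.

Let $\lambda\ne0$ be $W_{N\cap T}$-invariant. Let $\nu$ take the value 1 on all simple roots, and let $K_w$ contain $\lambda+\epsilon\nu$ for small $\epsilon>0$. For $j\in N\cap T$, the root $\alpha_j$ is a nonnegative combination of those $w\alpha_i$ on which $\lambda$ vanishes. These are positive roots, so $\alpha_j$ is one of them. By (F3), $\sigma_w^{-1}$ is an admissible ribbon. Then (4) and Lemma 4.2(a) give $f(\lambda)>0$.

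By (3) and Lemma 4.2(b), the convex function $f$ is $W_{N\cap T}$-invariant. Averaging gives $f\ge0$ everywhere, so $0\in\Pi$. Thus $x-y$ is a convex combination of classes $[B]$. It follows that the largest subobject $B_{\max}\in\mathcal H_T$ of $M$ involves every index of $T$. A composition series of $B_{\max}$ shows that $\Pi$ has nonempty interior.

The set $\{f=0\}$ is therefore an invariant convex cone containing no line. If it were nonzero, averaging would give a nonzero invariant element, which we have excluded. This proves Step 2.

*Step 3. Conclusion.*

Let $L$ be a layer of degree less than $n$ with no nonzero subobject in $\mathcal H_T$. Then $(y,[L])\le0$, because if $L$ involves $o$ then $y_o=0$.

Let $B\subseteq M$ lie in $\mathcal H_T$. We have $h^0(B,L)=0$, and $h^1(M,L)=0$ by Lemma 3.2(a). So $h^1(M/B,L)=0$. By (1), $([M/B],[L])\ge0$, with equality only if $M/B\perp L$.

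By Step 2, $y$ is a convex combination of such classes in which any prescribed $[M/B]$ has positive weight. Hence $L\perp M/B$ for every $B$. Taking $B=0$ gives $L\perp M$. Taking a composition series of $B_{\max}$ gives $L\perp\mathcal H_T$.

If $l<n$, this applies to $H^lX$ and contradicts the definition of $l$. So $l=n$, and it applies to every lower layer. This is the second alternative. ∎

Call an object *connected* if it is not a direct sum of two nonzero orthogonal objects.

**Corollary 4.4.** *Let $X$ be tight and connected, with $o$ occurring in at most one layer, and with $X\perp P_j$ for $j\in N$. Then some $N$-ribbon moves $X$ into a shift of $\mathcal H$.*

*Proof.* Choose an $N$-ribbon $r$ and an interval $[b,n]$ with $rX\in\mathcal C^{[b,n]}$, minimising first $n-b$ and then $|y(rX)|$. If $b<n$, Proposition 4.3 makes the top layer split off orthogonally. Both summands are nonzero by minimality of $n-b$, a contradiction. ∎

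## 5. Faithfulness

**Proposition 5.1.** *Let $m_{os}=3$ for all $s\in S$, and put $P=\bigoplus_{i\in I}P_i$. If $g\in A$ and $gP\in\mathcal C^{\le0}$, then $g^{-1}$ is positive. In particular, $gP\cong P$ implies $g=1$.*

*Proof.* Let $\mathcal O_n=\{g\in A:gP\in\mathcal C^{\le n}\}$, viewed as a graph with edges $\{g,sg\}$. It is closed under $g\mapsto s^{-1}g$. We first show that, for $n\ge1$, two elements of $\mathcal O_{n-1}$ joined in $\mathcal O_n$ are joined in $\mathcal O_{n-1}$.

For $g\in\mathcal O_n$, write $x(g)=[H^n(gP)]$, with associated data $y(g)$ and $T(g)$. Give $g$ *height* $-1$ if $g\in\mathcal O_{n-1}$, and height $|y(g)|$ otherwise.

Fix $g$ of nonnegative height, and put $x=x(g)$ and $y=y(g)$. A *cell* at $g$ is a set $A_Tg\cap\mathcal O_n$, where $T\supseteq T(g)$ is spherical and $(y,\alpha_i)=0$ for $i\in T$. Call an element *low* if its height is less than that of $g$.

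*(i) The cell with $T=T(g)$ contains a low element.* This follows from Proposition 4.3 with $N=\emptyset$. Indeed, every translate of $P$ is tight and connected, and involves $o$ exactly in layer 0. So the second alternative forces $H^n=0$.

*(ii) If $g'=s^{\pm1}g\in\mathcal O_n$ has height at most that of $g$, then $T(g)\cup\{s\}$ defines a cell at $g$.* The vector $x'=x(g')$ differs from $x$ only at $s$. Lemma 3.1(b) gives $x'_s\ge x_s-(x,\alpha_s)$, an inequality which is symmetric in $g$ and $g'$.

Suppose $s\notin T(g)$. Then $(x,\alpha_s)\le(y,\alpha_s)\le0$, so $x'\ge x$ and $y(g')=y$. If $x'_s>x_s$, then $T(g)\cup\{s\}=T(g')$. Otherwise $(x,\alpha_s)=(y,\alpha_s)=0$, so $s\in T(g)^\perp$. Either case proves (ii).

*(iii) The low elements of a cell form a connected graph.* If $y=0$, they form the set $A_Tg\cap\mathcal O_{n-1}$. This is downward closed in a lattice, hence connected.

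Let $y\ne0$. By Lemma 4.1(b), an element $k$ of the cell is low exactly when $x(k)_i<y_i$ for some $i\in T$. For any $k$ in the cell, let $\mathcal N(k)$ be the set of low elements of the form $\sigma_w^{-1}k$ with $w\in W_T$. Let $f$ be the function attached to $H^n(kP)$. By Lemma 4.2(a), $\sigma_w^{-1}k$ is low exactly when $K_w$ meets the open convex set $\{f<0\}$. So $\mathcal N(k)$ is connected.

Suppose $\mathcal N(k)\ne\emptyset$ and $sk\in\mathcal O_n$, with $s\in T$. By Lemmas 3.1(d) and 4.2(b), the set $\{f<0\}$ meets a chamber $K_w$ with $w^{-1}\alpha_s>0$. Then $\sigma_w^{-1}k=\sigma_{\bar sw}^{-1}sk$ lies in $\mathcal N(k)\cap\mathcal N(sk)$.

It therefore suffices to show that any two elements $g_1,g_2$ of the cell have a common upper bound in the cell. If $sk$ and $tk$ lie in the cell, then so does their join, by Lemma 3.1(c,d). So upward moves in $\mathcal O_n\cap[g_1\wedge g_2,\,g_1\vee g_2]$ are locally confluent. This set is finite, so Newman's lemma gives the upper bound.

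Now take a path in $\mathcal O_n$ with ends in $\mathcal O_{n-1}$, whose greatest height is nonnegative. Let $g_1,\dots,g_m$ be a maximal subpath of that height, with neighbours $k_0$ and $k_{m+1}$ on the path. Adjacent elements have comparable $y$, so all the $g_j$ have the same $y$.

By (i), choose a low $k_j\in A_{T(g_j)}g_j$ for $1\le j\le m$. By (ii), consecutive elements of $k_0,\dots,k_{m+1}$ lie in a common cell. By (iii), we can replace the subpath by a low one. This process terminates by Lemma 4.1(c), proving the claim. Every path in $A$ lies in some $\mathcal O_n$, so $\mathcal O_0$ is connected.

It remains to show that if $g^{-1}$ is positive and $sg\in\mathcal O_0$, then $(sg)^{-1}$ is positive (compare [BT]). We use induction on the length of $g^{-1}$. Since $s\notin\mathcal O_0$, we have $g\ne1$. So $(tg)^{-1}$ is positive for some $t\in S$, and we may assume $t\neq s$.

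By Lemma 3.1(c,d), $\sigma_wg\in\mathcal O_0$ for all $w\in W_{\{s,t\}}$. By induction, the inverses of $tg,\ stg,\ tstg,\dots$ are positive, of decreasing length, as long as the alternating prefix is reduced. Hence $m_{st}<\infty$ and $(\Delta_{\{s,t\}}g)^{-1}$ is positive. Therefore so is $(sg)^{-1}$. ∎

Since $gsg^{-1}$ acts as $\mathrm{tw}_{gP_s}$, we obtain in every Artin group
$$gP_s\approx P_t\ \Longrightarrow\ gsg^{-1}=t.\tag{5}$$

## 6. Proof of Theorem B

Put $m_{oj}=2$ for $j\in N$, and $m_{oj}=3$ for $j\in S\setminus N$. The object $X=gP_o$ is tight and connected, and involves $o$ only in layer 0. Each $j\in gNg^{-1}$ fixes $X$, so $h^k(P_j,X)=h^{k+1}(P_j,X)$ for all $k$. Thus $X\perp P_j$.

By Corollary 4.4, there is a $gNg^{-1}$-ribbon $r$ with $M=rX\in\mathcal H$. Choose $r$ so that $x=[M]$ has minimal $|x|$, and put $N'=rgN(rg)^{-1}$.

Suppose $(x,\alpha_i)>0$ for some $i\in S$. Let $J$ be the irreducible component of $N'\cup\{i\}$ containing $i$. If $J$ were non-spherical, its Perron–Frobenius vector $v$ would give $0\ge(v,x)=v_i(\alpha_i,x)>0$. So $J$ is spherical.

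Since $h^0(M,M)=1$ and $M\notin\mathcal H_{\{i\}}$, the object $M$ cannot have both a nonzero subobject and a nonzero quotient in $\mathcal H_{\{i\}}$. It has neither in $\mathcal H_{N'}$. By Lemma 3.1(c), one of $\Delta_J^{\pm1}M$ lies in $\mathcal H$. Its class is $w_Jx$, and $|w_Jx|<|x|$. This is a contradiction.

So $(x,\alpha_i)\le0$ for all $i\in S$, which implies $wx\ge x$ for all $w\in W$. The same holds for $\alpha_o$, which lies in the $W$-orbit of $x$. Hence $x=\alpha_o$ and $rgP_o\approx P_o$. By (5), applied to the Artin group on $I$, the element $rg$ commutes with $o$. Lemma 2.1(c) gives $rg\in A_N$. We have shown that
$$g=r^{-1}k,\quad\text{where } r^{-1}\text{ is an $N$-ribbon},\quad k\in A_N,\quad kNk^{-1}=N.\tag{6}$$

It remains to show that $k$ is an $N$-ribbon. We may treat each irreducible component separately, so assume that $N=S$ is irreducible. If $S$ is spherical, use (F2). If not, every $(S\setminus s)$-ribbon lies in $A_{S\setminus s}$. Applying (6) to $k$ and $S\setminus s$ gives $k\in A_{S\setminus s}$ for every $s$, so $k=1$. ∎

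**Remark 6.1.** The sets $J_i$ can be chosen inside the support $D$ of $g$. Indeed $N\subseteq D\cup D^\perp$ by Lemma 2.1(c), so we can apply Theorem B to $N\cap D$ in $A_D$.

**Remark 6.2.** The converse of (5) holds. By Theorem B it suffices to check it for $g=\Delta_J^{\pm1}$ and $s\in J\cup J^\perp$. In that case $gP_s$ has a single layer and has class $\pm\alpha_t$.

## 7. Complete graphs

**Theorem 7.1.** *If $R_S=R_U$ and both $S$ and $U$ are cliques, then $S$ and $U$ are conjugate.*

*Proof.* Every reflection lies in one irreducible factor of $A$, for either generating set. It follows that the two direct decompositions agree. So we may assume that the Coxeter diagrams $D_S$ and $D_U$ are connected.

Work in $\mathcal C=\mathcal C(S)$. For each $u\in U$, write $u=gsg^{-1}$ and put $E_u=gP_s$. Then $u$ acts as $\mathrm{tw}_{E_u}$. By Remark 6.2, each $P_s$ satisfies $P_s\approx kE_u$ for some $u\in U$ and some $k\in A=\langle U\rangle$. By (2), the objects $aE_u$ generate $\mathcal C$.

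*Step 1. For $u\ne v$, the number $h=h^*(E_u,E_v)$ is less than 2.* The argument is in the spirit of Keating [K].

Put $X_0=E_u$, $X_1=E_v$ and $X_{k+1}=\mathrm{tw}_{X_k}X_{k-1}$. By induction, $h^*(X_k,X_{k+1})=h$ and $\mathrm{tw}_{X_{k+1}}\mathrm{tw}_{X_k}=vu$. Thus $X_{k+2}\cong vuX_k[1]$. The element $(vu)^{m_{uv}}$ commutes with $u$ and $v$. So by Remark 6.2 the sequence $\ell_k=h^*(X_0,X_k)$ is periodic.

The triangle (2) gives $\ell_{k+1}+\ell_{k-1}\ge h\ell_k$. If $h\ge2$, the sequence is convex, hence constant. Then $h=\ell_2=\ell_0=2$.

Apply $\bigoplus_a\operatorname{Hom}^*(aX_0,-)$ to the triangle defining $X_2$. The three terms have weighted dimensions $4,2,2$, so the first map is onto. Thus the identity of $X_0$ factors through a sum of objects $aX_1[k]$. It follows that $X_0\cong aX_1[k]$ for some $a$ and $k$, and comparing $h^*$ gives $d(a)=1$. By (5), $u=v$, a contradiction.

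Since $d(a)\ge1$, either $h=0$, or $h^k(E_u,E_v)\ne0$ for exactly one degree $k=1+\mu(u,v)$. Duality gives $\mu(v,u)=-\mu(u,v)$.

Moreover, $h=0$ exactly when $u$ and $v$ commute. If $h=0$, then $uE_v\cong E_v$ and (5) applies. If they commute, then $\bar u[E_v]=\pm[E_v]$. Since $|([E_u],[E_v])|=h<2$, this forces $h=0$. Thus $\mu$ is a 1-cochain on $D_U$.

*Step 2. After shifting the $E_u$, we have $\mu=0$.*

Let $\Lambda$ be the group of integral 1-chains of $D_S$. Give $\operatorname{Hom}^1(aP_i,bP_j)$ the weight $[ij]=-[ji]\in\Lambda$, and give morphisms of degree 0 and 2 weight zero. Graded twisted complexes form a category $\tilde{\mathcal C}$, with a heart $\tilde{\mathcal H}$ whose simple objects are the $aP_i\langle\lambda\rangle$.

The twist functors lift to $\tilde{\mathcal C}$, and hence so do the $E_u$. An object with only scalar endomorphisms has at most one lift up to weight shift. So the objects $aE_u\langle\lambda\rangle$ generate $\tilde{\mathcal C}$, as before. For each oriented edge $uv$ of $D_U$, the one-dimensional morphism space of Step 1 has a weight $\psi(u,v)=-\psi(v,u)\in\Lambda$.

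Consider the finest decomposition of $\tilde{\mathcal C}$ into mutually orthogonal $\mathcal F$-stable summands. It can be read off from either family of generators. So the stabiliser of a summand in $\Lambda$ equals both $H_1(D_S)$ and $\psi(H_1(D_U))$. Thus $\psi$ maps $H_1(D_U)$ onto $H_1(D_S)$. Exchanging $S$ and $U$ shows that the ranks agree, so this map is an isomorphism.

Since $H_1(D_S)$ is a direct summand of $\Lambda$, there is a homomorphism $\theta\colon\Lambda\to\mathbb Z$ with $\mu=\theta\psi$ on $H_1(D_U)$. It suffices to show that $\theta$ vanishes on $H_1(D_S)$, for then $\mu$ is a coboundary.

Shift the $E_u$ so that $\mu=\theta\psi$ on every edge. The objects $aE_u\langle\lambda\rangle[\theta(\lambda)]$ then form a simple-minded collection; call its heart $\mathcal B$. Assign *level* $\theta(\lambda)$ to this simple object of $\mathcal B$, and also to the simple object $aP_i\langle\lambda\rangle$ of $\tilde{\mathcal H}$. Each heart has finitely many simple objects up to its $\Lambda$-symmetry. So there is a constant $c$ with the following properties.

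* An $\tilde{\mathcal H}$-simple of level $t$ has $\mathcal B$-layers only in degrees within $c$ of $t$.
* For a simple object of either heart, of level $t$, the composition factors of its layers in the other heart have levels within $c$ of $t$.

Suppose $\theta$ is positive on some embedded oriented cycle of $D_S$. Running around it repeatedly gives distinct simple objects $L_0,\dots,L_m$ of $\tilde{\mathcal H}$ with $\operatorname{Ext}^1(L_k,L_{k+1})\neq0$, where $L_0$ has level 0 and $L_m$ has level greater than $6c$.

We construct $Q_k\in\tilde{\mathcal H}$ with composition factors $L_k,\dots,L_m$, whose only simple quotient is $L_k$. Start with $Q_{m+1}=0$ and $Q_m=L_m$. We have $\operatorname{Hom}(L_k,Q_{k+2}[2])=\operatorname{Hom}(Q_{k+2},L_k)^*=0$. So a nonzero class in $\operatorname{Ext}^1(L_k,L_{k+1})$ lifts to $\operatorname{Ext}^1(L_k,Q_{k+1})$, and this defines $Q_k$.

Let $Q'\to Q_0\to Q''$ be the $\mathcal B$-truncation triangle, with $Q'$ in degrees at most $3c$ and $Q''$ in degrees greater than $3c$. By the choice of $c$, the $\tilde{\mathcal H}$-layers of $Q''$ involve only positive levels, and those of $Q'$ only levels at most $6c$. Consider the exact sequence
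$$H^0Q'\to Q_0\to H^0Q''$$
in $\tilde{\mathcal H}$. The second map is zero, since every nonzero quotient of $Q_0$ involves $L_0$. So the first map is onto. This is impossible, since $Q_0$ involves $L_m$. Step 2 follows.

*Step 3. Conclusion.* The objects $aE_u$ now form a simple-minded collection in $\mathcal C$, and $\bigoplus_uE_u$ is tight and connected. By Corollary 4.4, some $g\in A$ moves the heart of this collection into a shift of $\mathcal H$. Nested hearts are equal, so each $gE_u\approx P_s$ for some $s$. By (5), $gUg^{-1}\subseteq S$. Equality holds because $U$ generates $A$. ∎

**Corollary 7.2.** *If $R_S=R_U$, then every clique of $U$ is conjugate to a subset of $S$.*

*Proof.* Let $K\subseteq U$ be a clique. Choose $X\subseteq S$ minimal such that $K$ is conjugate into $A_X$, and assume $K\subseteq A_X$. By Lemma 2.1(a), the elements of $K$ are reflections of $(A_X,X)$.

If $X$ is not a clique, then $A_X$ is an amalgam of two proper standard parabolic subgroups. The elements of $K$ are elliptic in its Bass–Serre tree. If $u,v\in K$ had disjoint fixed trees, then $uv$ and $vu$ would translate along the bridge between them in opposite directions. This contradicts $(uv)^{m_{uv}}=(vu)^{m_{uv}}$. By Helly's property, $K$ fixes a vertex, contradicting minimality. So $X$ is a clique.

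The same holds with $S$ and $U$ exchanged. Among all conjugates of clique subgroups of $S$ or of $U$, choose a maximal one containing $K$. It exists by Lemma 2.1(a), and it is of both kinds. Its two generating sets have the same reflections by Lemma 2.1(a), so they are conjugate by Theorem 7.1. Finally, Lemma 2.1(a) conjugates $K$ into the generating set coming from $U$. ∎

## 8. From cliques to arbitrary graphs

A *marked generating set* of a group $G$ is an Artin generating set $V=S\sqcup Z$ such that $m_{zv}\in\{2,\infty\}$ whenever $z\in Z$. We call the elements of $S$ *main* and those of $Z$ *auxiliary*.

Two marked generating sets $V=S\sqcup Z$ and $V'=S'\sqcup Z'$ of $G$ are *matched* if:

* $\langle S\rangle=\langle S'\rangle$, a subgroup which we denote by $A$;
* each clique of $S$ is $A$-conjugate to a subset of $S'$, each clique of $Z$ is $A$-conjugate to a subset of $Z'$, and vice versa.

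In this section all twists are about sets of main generators, and $\sim$ denotes the equivalence they generate. It includes conjugation by $A$. A twist acts on each clique by a conjugation, so equivalent sets are matched.

**Theorem 8.1.** *Matched generating sets are equivalent.*

By Corollary 7.2, the case $Z=\emptyset$ proves Theorem A. The auxiliary generators serve to record constraints in an induction on $|S|$.

### 8.1. Preliminaries

Let $V,V'$ be matched. If $N\subseteq V$ and $N'\subseteq V'$ generate the same subgroup, then $N$ and $N'$ are matched. This follows from (F1), Lemma 2.1(a) and the inclusion $\pi_N(A)\subseteq A$.

An auxiliary generator is conjugate to no other element of $V$, as the abelianisation shows. So conjugacy gives a graph isomorphism $z\mapsto z'$ from $Z$ to $Z'$. Put
$$X_z=S\cap z^\perp,\qquad R_z=\{g\in A:gz'g^{-1}=z\}.$$
By Lemma 2.1(c), the centraliser of $z$ in $A$ is $A_{X_z}$. Hence
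$$R_z=A_{X_z}\,g=g\,\langle S'\cap z'^\perp\rangle\quad\text{for any }g\in R_z.\tag{7}$$
If $z_1$ and $z_2$ are adjacent, then $R_{z_1}\cap R_{z_2}\ne\emptyset$. For $C\subseteq Z$, put $X_C=\bigcup_{z\in C}X_z$, and let $\partial C$ be the set of elements of $V\setminus C$ adjacent to $C$.

A *cut* is a decomposition $V=V_1\cup V_2$ with no adjacency between $V_1\setminus V_2$ and $V_2\setminus V_1$. Its *separator* is $V_1\cap V_2$. It is *essential* if neither $V_i$ contains $S$.

**Lemma 8.2 (sliding).** *Let $V=V_1\cup V_2$ be a cut with separator $Y$. If $g\in\langle S\cap V_1\rangle$ and $gYg^{-1}\subseteq V_1$, then $V\sim V_1\cup gV_2g^{-1}$.*

*Proof.* By Theorem B and Remark 6.1, it suffices to treat $g=\Delta_J^{\pm1}$ with $J\subseteq S\cap V_1$ and $Y\subseteq J\cup J^\perp$. This case is the twist of $V_2\setminus(J\cup J^\perp)$ about $J$. ∎

### 8.2. The case $S=S'$

Call $X\subseteq S$ *$g$-standard* if $A_X$ is generated by a subset of $gSg^{-1}$. In that case call the coset $R=A_Xg$ *flat*. A union of $g$-standard sets is $g$-standard.

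For a flat coset $R=A_Xg$, the element $g_R=\pi_X(g)^{-1}g$ depends only on $R$. Let $D(R)$ be its support. By (F4), $R$ meets $A_D$ exactly when $D(R)\subseteq D$. By Lemma 2.1(a,c),
$$g_R^{-1}Xg_R\subseteq S,\qquad X\subseteq D(R)\cup D(R)^\perp.\tag{8}$$

**Lemma 8.3.** (a) *If $S\setminus s$ is $g$-standard, then $g\in A_{S\setminus s}\Delta_J^k$ for some $k$, where $J$ is the irreducible component of $S$ containing $s$. Here $\Delta_J^k$ is read as 1 if $J$ is not spherical.*

(b) *If $X$ is $g$-standard and $N\subseteq S$, then $X\cap N$ is $\pi_N(g)$-standard in $A_N$.*

(c) *Let $S$ be irreducible and the union of two proper $g$-standard subsets $X_1,X_2$. Then some $\Delta_S^kg$ lies in a proper standard parabolic subgroup, with the convention of (a).*

*Proof.* (a) Put $R=A_{S\setminus s}g$. By Theorem B, $g_R^{-1}$ is an $(S\setminus s)$-ribbon. Each of its factors is either $\Delta_J^{\pm1}$ or lies in the subgroup generated by the current image of $S\setminus s$.

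(b) Let $p=\pi_N(g)$. By Lemma 2.1(b), $A_{X\cap N}\le pA_{N_0}p^{-1}$, where the $\bar p\alpha_x$ for $x\in N_0$ are linearly independent roots of $W_{X\cap N}$. So $|N_0|\le|X\cap N|$, and the two groups are equal by Lemma 2.1(a).

(c) Put $Y=X_1\cap X_2$. Choose a path in the Coxeter diagram from some $x\in X_2\setminus Y$ to some $q\in X_1\setminus Y$, with interior in $Y$. Put $N=X_1\cup\{x\}$ and $p=\pi_N(g)$. By (b), both $X_1$ and $Y\cup\{x\}$ are $p$-standard in $A_N$. By (a), $pNp^{-1}=kNk^{-1}$ for some $k\in A_{X_1}$.

The coset $R=A_{Y\cup\{x\}}k$ is flat, and $D=D(R)\subseteq X_1$. So $x\notin D$. By (8), a vertex of $Y\cup\{x\}$ outside $D$ lies in $D^\perp$, so its neighbours in the Coxeter diagram also lie outside $D$. Following the path gives $q\notin D$. Hence $k\in A_{X_1\setminus q}$.

By Lemma 2.1(a), the $|X_1|$ elements of $gSg^{-1}$ that generate $A_{X_1}$ lie in $kNk^{-1}\cap A_{X_1}=kX_1k^{-1}$. So $kX_1k^{-1}\subseteq gSg^{-1}$, and $X_1\setminus q$ is $g$-standard. Therefore $S\setminus q=(X_1\setminus q)\cup X_2$ is $g$-standard. Now apply (a). ∎

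**Lemma 8.4.** *Theorem 8.1 holds when $S=S'$.*

*Proof.* The cosets $R_z$ are flat by (7). Put $D_z=D(R_z)$. If all $D_z$ are empty, then $Z=Z'$. Otherwise we show how to decrease $\sum_z|D_z|$ without changing $S$.

Let $E$ be maximal among the irreducible components of all the $D_z$. Let $C$ be a connected component of the set of $z$ for which $E$ is an irreducible component of $D_z$. By (8), $X_C\subseteq E\cup E^\perp$.

Let $z_1\in Z\cap\partial C$ be adjacent to $z\in C$. Since $R_z$ meets $R_{z_1}$, we have
$$E\subseteq X_{z_1}\cup D_{z_1}\subseteq D_{z_1}\cup D_{z_1}^\perp .$$
If $E\subseteq D_{z_1}$, maximality would put $z_1$ in $C$. Hence $E\subseteq X_{z_1}$. We conclude that $\partial C\subseteq E\cup E^\perp$.

By Lemma 8.2, we may therefore conjugate $C$ by any $k\in A_E$ with $k(X_C\cap E)k^{-1}\subseteq E$. This replaces $R_z$ by $kR_z$ for $z\in C$.

For $z\in C$, the coset $R_z$ is the product of a flat coset $R_z^E$ in $A_E$ and a coset in $A_{E^\perp}$. We have $D(R_z^E)=E$, and in particular $E\not\subseteq X_z$. It suffices to find $k$ as above such that some $kR_z^E$ meets a proper standard parabolic subgroup of $A_E$.

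For connected $C_1\subseteq C$, the cosets $R_z^E$ with $z\in C_1$ lie in a single coset $R_{C_1}^E$ of $A_{X_{C_1}\cap E}$. This coset is flat, as one sees by adding one vertex at a time.

If $E\not\subseteq X_C$, take $k=g_R^{-1}$ with $R=R_C^E$. Then $kR$ is a proper standard parabolic subgroup of $A_E$.

If $E\subseteq X_C$, take a maximal connected $C_1\subseteq C$ with $E\not\subseteq X_{C_1}$. Take a neighbour $z\in C\setminus C_1$ and an element $g\in R_{C_1}^E\cap R_z^E$. Then $E$ is the union of the proper $g$-standard sets $X_{C_1}\cap E$ and $X_z\cap E$. Lemma 8.3(c) provides $k$ as a power of $\Delta_E$. ∎

### 8.3. A common cut

**Lemma 8.5.** *Let $V,V'$ be matched, with $S'$ not a clique. After replacing $V$ by an equivalent set, there are essential cuts $V=V_1\cup V_2$ and $V'=V_1'\cup V_2'$ with $\langle V_i\rangle=\langle V_i'\rangle$ for $i=1,2$.*

*Proof.* Choose an essential cut $V'=V_1'\cup V_2'$ whose separator $Y'$ has minimal size. Let $\mathcal T$ be the Bass–Serre tree of the corresponding amalgam, with base edge $e_0$. The group $A$ preserves the subtree $Ae_0$ and has no fixed point.

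Every element of $V$ is elliptic. Adjacent elements have a common fixed point, because they either commute or form a clique of $S$. So each edge $e$ of $\mathcal T$ defines a cut of $V$, whose two parts consist of the generators fixing a vertex on a given side of $e$. Its separator $Y_e$ consists of the generators fixing $e$. This cut is essential exactly when $e$ lies in the smallest subtree $K$ that meets the fixed tree of every $s\in S$. The tree $K$ is finite, has at least one edge, and lies in $Ae_0$.

Let $e$ be an edge of $K$, with stabiliser $G_e$. Apply the same construction with the roles reversed, using the tree of the cut of $V$ defined by $e$. We obtain an essential cut of $V'$ whose separator $Y''$ is conjugate into $\langle Y_e\rangle\le G_e$. Now $G_e$ is conjugate to $\langle Y'\rangle$, and $|Y''|\ge|Y'|$. So Lemma 2.1(a) gives
$$\langle Y_e\rangle=G_e.$$

Choose $V$ in its equivalence class so that $K$ has as few edges as possible. For a vertex $v$ of $K$, let $S_v$ be the set of main generators fixing $v$. The Artin presentation shows that $A$ is the fundamental group of the tree of groups over $K$ with vertex groups $\langle S_v\rangle$ and edge groups $\langle S\cap Y_e\rangle=A\cap G_e$. Its Bass–Serre tree maps equivariantly onto $Ae_0$.

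Suppose this map is not injective. Then it folds two edges at a vertex. The edge groups are the full $A$-stabilisers, so there are distinct edges $e,e'$ of $K$ at a vertex $v$, and $g\in\langle S_v\rangle$, with $ge'=e$. Replacing $g$ by $\pi_{Y_e}(g)^{-1}g$, we may assume $gY_{e'}g^{-1}\subseteq Y_e$.

Let $K^-$ and $K^+$ be the components of $K\setminus e'$, with $v\in K^-$. In the cut defined by $e'$, conjugate the $K^+$ side by $g$, using Lemma 8.2. Every new main generator fixes a vertex of the subtree $K^-\cup gK^+$. This subtree has fewer edges than $K$, a contradiction.

So the map is an isomorphism, and $K$ is a single edge. After conjugating by $A$, we have $K=e_0$. Put $Y=Y_{e_0}$, and let $S_1,S_2$ be the sets $S_v$ at its two ends. Then $\langle Y\rangle=\langle Y'\rangle$ and $\langle S_i\rangle=\langle S'\cap V_i'\rangle$. Put
$$G_i=\langle S_i\cup Y\rangle=\langle (S'\cap V_i')\cup Y'\rangle.$$

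It remains to place the auxiliary generators outside $Y$. Let $C$ be a connected component of $Z\setminus Y$. The corresponding component $C'$ of $Z'\setminus Y'$ lies in some $V_i'$, and then $\partial C'\subseteq G_i$.

Choose $z\in C$ and $k\in R_z$. The coset $A_{X_C}k$ contains $R_{z_1}$ for every $z_1\in C$, and it meets $R_{z_1}$ for every $z_1\in Z\cap\partial C$. Using (7), and the symmetric statement for $V'$, we get
$$k^{-1}\langle\partial C\rangle k=\langle\partial C'\rangle,\qquad k^{-1}\langle C\cup\partial C\rangle k=\langle C'\cup\partial C'\rangle .$$
Put $p=\pi_{S_i\cup Y}(k^{-1})\in\langle S_i\rangle$. By Lemma 2.1(a), the element $g=p^{-1}k^{-1}\in A$ conjugates $\partial C$ into $S_i\cup Y$. By Lemma 8.2 we may replace $C$ by $gCg^{-1}$, leaving all other generators unchanged. Then $\partial C\subseteq S_i\cup Y$ and $\langle G_i,C\rangle=\langle G_i,C'\rangle$.

Do this for every $C$. Let $V_i$ be the union of $S_i$, $Y$ and the components $C$ with $C'\subseteq V_i'$. ∎

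### 8.4. Two lemmas on twists

Let $Y\subseteq V$. Say that the twist of $B$ about $J$ *fixes* $Y$ if $B\cap Y=\emptyset$. Say that it is *internal* to $Y$ if $J\subseteq Y$. Both kinds preserve $\langle Y\rangle$. In a sequence of twists, these terms refer to the current image of $Y$.

**Lemma 8.6.** *Let $J\subseteq Y$ be irreducible. A twist fixing $Y$ does not change the partition of $Y\setminus(J\cup J^\perp)$ induced by the connected components of $V\setminus(J\cup J^\perp)$.*

*Proof.* Consider the twist of $B$ about $L$, with $B\cap Y=\emptyset$. Take a shortest path in $V\setminus(J\cup J^\perp)$ between two elements of $Y$. A maximal subpath in $B$ is flanked by two distinct non-adjacent vertices of $L\cup L^\perp$. Both must lie in $L^\perp$. So the twisted path is again a path.

Suppose the image of one of its vertices $v\in B$ lies in the new $J^\perp$. Since $J\cap B=\emptyset$, we get $J\subseteq L\cup L^\perp$. So $J\subseteq L$ or $J\subseteq L^\perp$. In the first case the flanking vertices lie in $J^\perp$. In the second case $\Delta_L$ commutes with $J$, so $v\in J^\perp$. Both are impossible, so the twisted path avoids $J\cup J^\perp$. The inverse twist gives the converse. ∎

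Define a labelled graph $V^*$ as follows. In the defining graph of $V$, subdivide every edge of label at least 3 that is not contained in $Y$, and label both halves by 2. Declare all vertices outside $Y$ auxiliary. Then $V^*$ is a marked generating set of an Artin group containing $\langle Y\rangle$, and its set of main generators is $S\cap Y$.

**Lemma 8.7.** *Every twist of $V$ internal to $Y$ extends to a twist of $V^*$, and every twist of $V^*$ restricts to an internal twist of $V$. Corresponding twists have the same effect on $Y$. They commute with the construction $V\mapsto V^*$ on labelled graphs.*

*Proof.* Let $J\subseteq S\cap Y$ be irreducible and spherical. An old vertex lies in $J\cup J^\perp$ in $V^*$ exactly when it does so in $V$. The midpoint of an edge $pq$ lies in $J^\perp$ exactly when $J=\{p\}$ or $J=\{q\}$. So the connected components of $V\setminus(J\cup J^\perp)$ are the nonempty traces of those of $V^*\setminus(J\cup J^\perp)$.

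On labelled graphs, the twist of $B$ reattaches the edges from $B$ to $J$ by the permutation of $J$ induced by $\Delta_J$. This permutation is trivial when $|J|=1$. So reattachment commutes with the subdivision. ∎

### 8.5. Proof of Theorem 8.1

We use induction on $|S|$, allowing any number of auxiliary generators. If $S'$ is a clique, it is $A$-conjugate to $S$, and Lemma 8.4 applies.

Otherwise, take the cuts of Lemma 8.5, with separators $Y$ and $Y'$. Then $\langle Y\rangle=\langle Y'\rangle$. The pairs $(V_i,V_i')$ and $(Y,Y')$ are matched, and have fewer than $|S|$ main generators.

**Claim 1.** *Let $U,U'$ be matched sets with fewer than $|S|$ main generators, and let $N\subseteq U\cap U'$. Then they are related by twists fixing $N$.*

Add to both sets auxiliary generators $c$ and $c_y$, for $y\in N$, with edges $cc_y$ and $c_yy$ labelled 2. Let $N^+$ consist of $N$ and the new generators. The enlarged sets are matched generating sets of $\langle U\rangle*_{\langle N\rangle}\langle N^+\rangle$. By induction they are equivalent.

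For any nonempty set $J$ of main generators, $N^+\setminus(J\cup J^\perp)$ is connected, so it lies on one side of any twist about $J$. Up to conjugation, twisting one side is the same as twisting the other in the opposite direction. So we can arrange that all the twists fix $N^+$.

The sequence then ends at a conjugate of the enlarged $U'$, by an element of the main subgroup that centralises $c$. This element is trivial by Lemma 2.1(c). Deleting the new generators proves Claim 1.

**Claim 2.** *For $i=1,2$, some sequence of twists of $V_i$ internal to $Y$ takes $Y$ to $Y'$.*

Add an auxiliary generator $c$ to $V_i$ and to $V_i'$, adjacent exactly to $Y$ and to $Y'$ respectively. We obtain two generating sets of
$$\langle V_i\rangle*_{\langle Y\rangle}\big(\langle Y\rangle\times\langle c\rangle\big).$$
They are matched, because $(V_i,V_i')$ and $(Y,Y')$ are. By induction they are equivalent.

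As before, arrange that no twist moves $c$. The remaining conjugation is by an element of $\langle S'\cap Y'\rangle$, by Lemma 2.1(c), so it is a product of internal twists. At each stage the image of $Y$ is $c^\perp$. If a twist about $J$ has $c\in J^\perp$, it is internal. Otherwise $c$ lies on the unmoved side, and the twist fixes $c^\perp$.

Deleting $c$, we get a sequence of pairs $(V^{(j)},Y^{(j)})$ from $(V_i,Y)$ to $(V_i',Y')$. Each step either fixes $Y^{(j)}$ or is internal to it.

We now construct sets $\tilde V^{(j)}\supseteq Y^{(j)}$, starting from $V_i$ and using only internal twists. If step $j$ fixes $Y^{(j)}$, do nothing. Suppose it is internal, about $J$. By Claim 1 and Lemma 8.6, the sets $V^{(j)}$ and $\tilde V^{(j)}$ induce the same partition of $Y^{(j)}\setminus(J\cup J^\perp)$. So $\tilde V^{(j)}$ has a twist about $J$ with the same effect on $Y^{(j)}$. This proves Claim 2.

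**Claim 3.** *Some sequence of twists of $V$ internal to $Y$ takes $Y$ to $Y'$.*

The set $V^*$ has the cut $V_1^*\cup V_2^*$, with separator $Y$. By Claim 2 and Lemma 8.7, each $V_i^*$ is equivalent to a marked generating set $U_i^*\supseteq Y'$ of $\langle V_i^*\rangle$. So $U^*=U_1^*\cup U_2^*$ is a marked generating set of
$$\langle V^*\rangle=\langle V_1^*\rangle*_{\langle Y\rangle}\langle V_2^*\rangle .$$
It is matched with $V^*$, because every clique lies on one side of the cut.

The set $V^*$ has $|S\cap Y|<|S|$ main generators. So $V^*\sim U^*$ by induction. This equivalence takes $Y$ to $Y'$, since each consists of all main generators together with the auxiliary generators in the same prescribed conjugacy classes. Lemma 8.7 transfers the sequence to $V$, proving Claim 3.

Twists internal to $Y$ preserve the cut of $V$ and both subgroups $\langle V_i\rangle$. By Claim 3 we may therefore assume $Y=Y'$. By Claim 1, $V_1$ is related to $V_1'$ by twists fixing $Y$. Each of these is also a twist of $V$ fixing $V_2$. After performing them, we take $V_2$ to $V_2'$ in the same way. Hence $V\sim V'$.

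This proves Theorem 8.1, and with Corollary 7.2 it proves Theorem A. ∎
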